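\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{titlesec}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{1em}{}
\usepackage{hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_p}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\On}{\mathbf{O}_n}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Eisenstein Hecke algebras in every rank and invariants of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
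\maketitle

\begin{abstract}
Let $E$ be an imaginary quadratic field. For every $n\geq2$ and all but finitely many primes $p$ split in $E$, we compute the $p$-adic Hecke algebra of the polarized cusp forms on $\GL_n$ over $E$ whose Galois representations are residually trivial and unramified outside $p$. It is the completed ring of orthogonal invariants of one $n\times n$ matrix. This proves the conjectured density of automorphic points for the trivial residual representation, in every dimension. We also treat $p$-rational CM fields of higher degree.
\end{abstract}

\section{Introduction}

Let $p$ be an odd prime and $n\geq2$ an integer. Let $k$ be an imaginary quadratic field, $F$ a totally real solvable Galois extension of $\Q$ of degree $d$, and $E=Fk$. We write $M$ for the maximal pro-$p$ extension of $E$ unramified outside $p$, we put $\Gamma=\Gal(M/E)$, and we fix a complex conjugation $c\in\Gal(M/F)$. The continuous representations
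\[
\rho:\Gamma\rightarrow\GL_n(\Qb)
\]
are exactly the $p$-adic Galois representations of $E$ which are unramified outside $p$ and whose reduction has trivial semisimplification. We call $\rho$ \emph{odd polarized} if there is a non-degenerate symmetric bilinear form with
\[
\langle\rho(g)x,\rho(cgc)y\rangle=\langle x,y\rangle\qquad\mbox{for all }g\in\Gamma.
\]
Some of these representations are attached to polarized cuspidal automorphic representations $\pi$ of $\GL_n(\mathbb{A}_E)$. Let $\mathcal{A}_n$ be the set of such $\pi$, of all regular weights and all levels at $p$, and let $\T_n$ be the complete $\Z_p$-algebra generated by the Hecke operators acting on them (see section \ref{sub:Hecke}).

The conjecture of Gouv\^ea and Mazur \cite{GM}, extended to polarized representations by Chenevier \cite{Ch1}, is that automorphic points are Zariski dense in the odd deformation spaces. Here it predicts that every odd polarized $\rho$, geometric or not, comes from a system of eigenvalues of $\T_n$. We prove this, and determine $\T_n$, under the following assumption.

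\medskip
\noindent\textbf{H($E$):} The prime $p$ is unramified in $F$ and split in $k$, no prime of $E$ dividing the discriminant of $E$ has norm $\equiv1\bmod p$, and $E$ is $p$-rational.
\medskip

The last condition means that $\Gamma$ is a free pro-$p$ group. For $E=k$, the assumption holds at all but finitely many split primes. Moreover every odd $p$ satisfies it for a suitable $k$ (see section \ref{sub:examples}).

Let $V$ be the space of tuples $(X_0,X_1,\dots,X_d)$ of $n\times n$ matrices with $X_0$ skew-symmetric and $X_1,\dots,X_d$ symmetric. The orthogonal group $\On$ acts on $V$ by conjugation. If $d=1$, then $V$ is the space of all $n\times n$ matrices. Our main result is theorem \ref{thm:Main}:

\medskip
\noindent\textbf{Theorem.} \textit{Assume} \textbf{H($E$)}. \textit{Then
\[
\T_n\simeq\Z_p[[V]]^{\On}.
\]
In particular $\T_n$ is a domain of dimension $1+dn(n+1)/2$. Every odd polarized representation $\rho:\Gamma\rightarrow\GL_n(\Qb)$ is attached to a continuous morphism $\T_n\rightarrow\Qb$.}
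\medskip

This is an analogue in arbitrary rank of the theorem of Nicolas and Serre \cite{NS} on modular forms modulo $2$, whose Galois interpretation is due to Bella\"iche \cite{Be} and Chenevier \cite{Ch2}. For $n=2$ and $d=1$ the ring is a power series ring in three variables. In higher rank it is far from regular:

\medskip
\noindent\textbf{Corollary.} \textit{At least $2^{n-1}/n$ elements are needed to generate $\T_n$ as a topological $\Z_p$-algebra.}
\medskip

The theorem also has consequences in which no self-duality is assumed:

\medskip
\noindent\textbf{Corollary.} \textit{Every continuous representation $\Gamma\rightarrow\GL_m(\Qb)$ is a direct summand of a representation attached to a point of $\T_{2m}$. The field $M$ is the compositum of the fields cut out by the Galois representations of the $\pi\in\mathcal{A}_n$, for $n\geq2$.}
\medskip

In dimension $2$, density theorems were proved by Gouv\^ea and Mazur \cite{GM} and B\"ockle \cite{Bo}; see Zhang \cite{Zh} for reducible residual representations. Chenevier \cite{Ch1} treated dimension $3$, and Hellmann, Margerin and Schraen \cite{HMS} treated any dimension under Taylor--Wiles hypotheses. Hernandez and Schraen \cite{HS} then showed, with no assumption on the residual image, that the closure of the automorphic points contains \emph{some} irreducible components of the expected dimension. They reach the whole space when the residual representation is irreducible and unobstructed, or satisfies the hypotheses of Allen \cite{Al}. For $n\geq3$, we know of no reducible residual representation for which the full density had been proved, or the Hecke algebra computed.

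The theorem of Hernandez and Schraen is the deepest ingredient of our proof. We add two things to it. We show that all the odd polarized representations of $\Gamma$ lie in one irreducible family, whose ring we identify integrally. We also produce, in every rank, the automorphic point which their theorem requires, by means of the symmetric powers of Newton and Thorne \cite{NT}. The idea of describing representations through generators of a free pro-$p$ group, chosen compatibly with an action of order prime to $p$, is that of Boston \cite{Bos} and Greenberg \cite{Gr}.

We do not prove the conjecture for other residual representations or with tame ramification. Nor do we show that the geometric points of $\T_n$ are classical.

Section $2$ constructs the universal odd polarized representation of $\Gamma$. Section $3$ compares its ring of traces with the Hecke algebra.

\section{Invariants and the Universal Representation}

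Sections $2.1$ and $2.2$ deal with the ring of invariants. In section $2.3$ we choose generators of $\Gamma$ adapted to complex conjugation. We use them in section $2.4$ to define a family of representations, and we show in section $2.5$ that this family contains every odd polarized representation.

\subsection{~}\label{sub:notation}

Let $\On$ be the orthogonal group scheme of the sum of $n$ squares over $\Z_p$. It is smooth because $p$ is odd. We view $X_0,\dots,X_d$ as generic matrices with entries in the graded polynomial ring $\Z_p[V]$, and we set
\[
A=\Z_p[V]^{\On}=\bigoplus_{j\geq0}A_j,\qquad R=\Z_p[[V]]^{\On}=\prod_{j\geq0}A_j,\qquad N=d\,\frac{n(n+1)}{2}.
\]
We write $A_+=\oplus_{j>0}A_j$. For a matrix $Y$ and $1\leq t\leq n$, let $\sigma_t(Y)$ be the trace of $\wedge^tY$. A \emph{word} is a non-empty product of the matrices $X_i$.

\subsection{~}

Over an infinite field of characteristic different from $2$, the orthogonal invariants of several matrices are generated by the $\sigma_t$ of the products of these matrices and their transposes. This is due to Procesi \cite{Pr} in characteristic $0$ and to Zubkov \cite{Zu} in general. We need an integral form.

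\begin{prop}\label{prop:invariants}
The $\Z_p$-algebra $A$ is generated by finitely many of the $\sigma_t(w)$, with $w$ a word. The ring $R$ is a complete noetherian local domain of dimension $N+1$. So is $R\otimes\mathcal{O}_L$, for every finite extension $L$ of $\Q_p$.
\end{prop}

\begin{proof}
As $p$ is odd, $V$ is an $\On$-equivariant direct summand of the space of all $(d+1)$-tuples of matrices. Every invariant on $V$ thus extends to that space. By Zubkov's theorem, the $\sigma_t(w)$ therefore generate $\Fb[V]^{\On}$. This algebra is of finite type, so finitely many of them suffice. Let $A'\subset A$ be the subalgebra that they generate.

Since $A$ is saturated in $\Z_p[V]$, the map $A\otimes\Fb\rightarrow\Fb[V]^{\On}$ is injective. Its composite with $A'\otimes\Fb\rightarrow A\otimes\Fb$ is surjective. Hence $A'_j+pA_j=A_j$ for every $j$, and $A'=A$ by Nakayama's lemma.

It follows that $R$ is the completion of $A$ at the maximal ideal $(p,A_+)$. A point of $V$ at which $X_1$ has distinct eigenvalues has a finite stabilizer, and $\On$ has only finitely many characters. Thus
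\[
\dim A[1/p]=\dim V-\dim\On=N,
\]
and $\dim R=N+1$. Finally $R\otimes\mathcal{O}_L$ is finite and free over $R$, and it is a subring of the domain $\mathcal{O}_L[[V]]$.
\end{proof}

\subsection{~}

Recall from \cite{MN} that $E$ is $p$-rational if and only if $\Gamma^{ab}\simeq\Z_p^{d+1}$, and that $\Gamma$ is then free of rank $d+1$. We assume \textbf{H($E$)} from now on.

\begin{lem}\label{lem:generators}
The group $\Gamma$ has free generators $\gamma_0,\dots,\gamma_d$ such that
\[
c\gamma_0c=\gamma_0\qquad\mbox{and}\qquad c\gamma_ic=\gamma_i^{-1}\quad\mbox{for }1\leq i\leq d.
\]
\end{lem}

\begin{proof}
By class field theory, $\Gamma^{ab}\otimes\Q_p$ is the quotient of $E\otimes\Q_p$ by the span of the logarithms of the units. This span is fixed by $c$. So the $(-1)$-eigenspace of $c$ on $\Gamma^{ab}$ has rank $d$, and the $(+1)$-eigenspace has rank $1$. Choose $g_0,\dots,g_d\in\Gamma$ lifting an eigenbasis, with $g_0$ lifting the fixed vector.

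For $i\geq1$, put $\gamma_i=g_i\cdot cg_i^{-1}c$. This element is inverted by $c$, and its class in $\Gamma^{ab}$ is twice that of $g_i$. The element $h=g_0^{-1}\cdot cg_0c$ is also inverted by $c$, and its class is trivial. Put $\gamma_0=g_0h^{1/2}$. Then
\[
c\gamma_0c=g_0h\cdot h^{-1/2}=\gamma_0.
\]
The $\gamma_i$ lift a basis of the Frattini quotient of the free pro-$p$ group $\Gamma$, so they generate it freely.
\end{proof}

\subsection{~}

The matrices in $\GL_n(\Z_p[[V]])$ which reduce to $1$ modulo the maximal ideal form a pro-$p$ group. There is therefore a unique continuous morphism
\[
\rho^u:\Gamma\rightarrow\GL_n(\Z_p[[V]]),\qquad\rho^u(\gamma_i)=(1+X_i)(1-X_i)^{-1}.
\]
The matrix $\rho^u(\gamma_0)$ is orthogonal and the other $\rho^u(\gamma_i)$ are symmetric. Checking on the generators, we find that
\begin{equation}\label{eq:polar}
\rho^u(cgc)={}^t\rho^u(g)^{-1}\qquad\mbox{for all }g\in\Gamma.
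\end{equation}
Let $\Gamma_0$ be the dense subgroup generated abstractly by the $\gamma_i$, and put
\[
\Delta=\prod_{i=0}^d\det(1-X_i^2)\in1+A_+.
\]
For $g\in\Gamma_0$, the function $\sigma_t(\rho^u(g))$ is invariant and has a power of $\Delta$ as denominator. It thus lies in $A[1/\Delta]\subset R$. Since $R$ is closed in $\Z_p[[V]]$, we get $\sigma_t(\rho^u(g))\in R$ for all $g\in\Gamma$.

\begin{prop}\label{prop:traces}
The $\Z_p$-algebra $R$ is topologically generated by the $\sigma_t(\rho^u(\Frob_v))$, where $1\leq t\leq n$ and $v\nmid p$ is a prime of $E$.
\end{prop}

\begin{proof}
Let $R'$ be the closed subalgebra generated by these elements. By Chebotarev's theorem, it contains $\sigma_t(\rho^u(g))$ for every $g\in\Gamma$. Amitsur's formula \cite{Am} expresses $\sigma_t$ of a sum of matrices as an integral polynomial in the $\sigma_s$ of their products. So $R'$ contains $\sigma_t(\rho^u(a))$ for every $a\in\Z_p[\Gamma]$, and by continuity for every $a\in\Z_p[[\Gamma]]$.

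Now $\gamma_i+1$ is a unit of the local ring $\Z_p[[\Gamma]]$, and
\[
X_i=\rho^u\big((\gamma_i-1)(\gamma_i+1)^{-1}\big).
\]
Hence $R'$ contains $\sigma_t(w)$ for every word $w$, and $R'=R$ by proposition \ref{prop:invariants}.
\end{proof}

\subsection{~}

An odd polarized representation need not be given to us with a self-dual lattice on which it is residually trivial. The next proof avoids choosing one.

\begin{prop}\label{prop:universal}
For every odd polarized $\rho:\Gamma\rightarrow\GL_n(\Qb)$, there is a unique continuous morphism of $\Z_p$-algebras $\lambda_\rho:R\rightarrow\Qb$ such that
\begin{equation}\label{eq:special}
\lambda_\rho\big(\sigma_t(\rho^u(g))\big)=\sigma_t(\rho(g))\qquad\mbox{for all }g\in\Gamma\mbox{ and all }t.
\end{equation}
\end{prop}

\begin{proof}
Uniqueness follows from proposition \ref{prop:traces}. Choose an orthonormal basis for the given form. As $\Gamma$ is topologically finitely generated, $\rho$ then takes values in $\GL_n(L)$ for a finite extension $L$ of $\Q_p$. Let $\mathfrak{m}_L$ be the maximal ideal of $\mathcal{O}_L$.

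By lemma \ref{lem:generators}, $\rho(\gamma_0)$ is orthogonal and the other $\rho(\gamma_i)$ are symmetric. Their eigenvalues reduce to $1$. We may thus define a point $x=(x_0,\dots,x_d)$ of $V(L)$ by
\[
x_i=(\rho(\gamma_i)-1)(\rho(\gamma_i)+1)^{-1}.
\]

Pick any $\Gamma$-stable lattice in $L^n$. On its reduction, $\Gamma$ acts through a finite $p$-group, hence by unipotent upper triangular matrices in a suitable basis. The $x_i$ preserve the lattice, and their reductions are strictly upper triangular. Therefore $\sigma_t(w)(x)\in\mathfrak{m}_L$ for every word $w$.

Let $b$ bound the degrees of the generators in proposition \ref{prop:invariants}. Evaluation at $x$ maps $A_j$ into $\mathfrak{m}_L^{\lceil j/b\rceil}$. It thus extends to a continuous morphism $\lambda_\rho:R\rightarrow\mathcal{O}_L$, which is still evaluation at $x$ on $A[1/\Delta]$. Since $\rho(\gamma_i)=(1+x_i)(1-x_i)^{-1}$, the identity \eqref{eq:special} holds on $\Gamma_0$. It holds on $\Gamma$ by continuity.
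\end{proof}

\section{The Density of Automorphic Points}

We define the Hecke algebra in section $3.1$. Sections $3.2$ and $3.3$ produce an element of $\mathcal{A}_n$ which is unramified at $p$. After recalling the theorem of Hernandez and Schraen in section $3.4$, we prove our theorem in section $3.5$ and its corollaries in section $3.6$. Section $3.7$ lists fields to which they apply.

\subsection{~}\label{sub:Hecke}

Fix an isomorphism $\Qb\simeq\mathbb{C}$, and let $\varepsilon$ be the $p$-adic cyclotomic character. To a regular algebraic, cuspidal, polarized automorphic representation $(\pi,\chi)$ of $\GL_n(\mathbb{A}_E)$ is attached a semisimple representation $r_\pi$ of the absolute Galois group $G_E$. It carries a non-degenerate symmetric form such that
\[
\langle r_\pi(g)x,r_\pi(cgc)y\rangle=\mu(g)\langle x,y\rangle,\qquad\mu=\varepsilon^{1-n}r_\chi.
\]
See \cite[Theorem 2.1.1]{BLGGT}; the symmetry is a theorem of Bella\"iche and Chenevier \cite{BC}.

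We let $\mathcal{A}_n$ be the set of those $\pi$ for which $\mu$ is trivial on $G_E$ and $r_\pi$ factors through $\Gamma$. Thus $r_\pi$ is odd polarized for $\pi\in\mathcal{A}_n$. For $v\nmid p$, the number $\sigma_t(r_\pi(\Frob_v))$ is the eigenvalue on $\pi_v$ of the $t$-th spherical Hecke operator, up to a power of the norm of $v$. We define
\[
\T_n\subset\prod_{\pi\in\mathcal{A}_n}\Qb
\]
as the closed $\Z_p$-subalgebra generated by the elements
\[
T_{v,t}=\big(\sigma_t(r_\pi(\Frob_v))\big)_{\pi\in\mathcal{A}_n}.
\]
A representation $\rho$ of $\Gamma$ is \emph{attached} to $\lambda:\T_n\rightarrow\Qb$ if $\lambda(T_{v,t})=\sigma_t(\rho(\Frob_v))$ for all $v$ and $t$.

Let $S$ be the set of places dividing $p$ or the discriminant of $E$. A prime $v\nmid p$ can ramify in a $p$-extension only if its norm is $\equiv1\bmod p$. By \textbf{H($E$)}, the group $\Gamma$ is therefore the maximal pro-$p$ quotient of $G_{E,S}$. In particular:

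\begin{lem}\label{lem:factors}
A continuous representation $G_{E,S}\rightarrow\GL_n(\Qb)$ whose reduction has trivial semisimplification factors through $\Gamma$.
\end{lem}

\subsection{~}

Let $-D$ be the discriminant of $k$ and $\delta$ its quadratic character. The following argument, which uses $p$-th powers to enlarge a space of congruent forms, is classical; compare \cite{Jo}.

\begin{lem}\label{lem:form}
For every large enough $m$, there is a cuspidal newform $f$ of weight $\kappa=p^{2m}$, level $D$ and character $\delta$, without complex multiplication, such that $a_\ell(f)$ reduces to $1+\delta(\ell)$ in $\Fb$ for every prime $\ell\nmid pD$.
\end{lem}

\begin{proof}
Let $h_k$ be the class number of $k$ and $w_k$ its number of roots of unity. Since $p$ is odd and unramified in $k$, it does not divide $w_k$. So the Eisenstein series
\[
G=\frac{h_k}{w_k}+\sum_{a\geq1}\Big(\sum_{e\mid a}\delta(e)\Big)q^a
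\]
of weight $1$, level $D$ and character $\delta$ has coefficients in $\Z_p$. Let $H$ be the Eisenstein series of level $1$, weight $2(p-1)$ and constant term $1$. Then $H\equiv1\bmod p$.

Let $\mathcal{M}$ be the module of modular forms of weight $\kappa$, level $D$ and character $\delta$ whose $q$-expansion has coefficients in $\Z_p$. As $2(p-1)$ divides $p^2-1$, it contains the forms
\[
G_j=G^{p^{2j}}H^{(\kappa-p^{2j})/(2p-2)},\qquad0\leq j\leq m.
\]
We have $G_j(q)\equiv G(q^{p^{2j}})\bmod p$. Comparing their first non-constant terms, we see that the $G_j$ are linearly independent in $\mathcal{M}/p\mathcal{M}$. Since $\kappa\equiv1\bmod(p-1)$, their classes are killed by $T_\ell-1-\delta(\ell)$ for all $\ell\nmid pD$. The localization of $\mathcal{M}$ at the corresponding maximal ideal of the Hecke algebra thus has rank at least $m+1$.

Over $\Qb$, this localization has a basis of eigenforms, all of which satisfy the required congruences. The cuspidal ones are new, because $\delta$ is primitive. The dimension of the space of Eisenstein series is at most the number of cusps. The number of forms with complex multiplication is also bounded independently of $\kappa$: they come from Hecke characters of prescribed infinity type and conductor dividing $D$, on finitely many quadratic fields. For large $m$, some member of the basis is therefore cuspidal without complex multiplication.
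\end{proof}

\subsection{~}\label{sub:point}

Let $\rho_f$ be the $p$-adic representation of $G_\Q$ attached to $f$, with determinant $\delta\varepsilon^{\kappa-1}$, and put
\[
r=\rho_f\otimes\varepsilon^{(1-\kappa)/2}.
\]
The exponent is a multiple of $p-1$. So $\det r=\delta$, and the reduction of $r$ has semisimplification $1\oplus\delta$.

\begin{prop}\label{prop:point}
There is a $\pi_0\in\mathcal{A}_n$, unramified above $p$, with $r_{\pi_0}\simeq\Sym^{n-1}r|_{G_E}$.
\end{prop}

\begin{proof}
By \cite[Theorem A]{NT}, every symmetric power of a non-CM newform of weight at least $2$ is automorphic and cuspidal. Thus $\Sym^{n-1}r$ comes from a regular algebraic, cuspidal, polarized representation of $\GL_n(\mathbb{A}_\Q)$. This representation is unramified outside $D$, and its multiplier is $\delta^{n-1}$.

The Zariski closure of the image of $r$ contains $\mathrm{SL}_2$ \cite{Ri}. Hence $\Sym^{n-1}r$ remains irreducible on $G_E$. As $E/\Q$ is solvable, its restriction is attached to a cuspidal polarized $\pi_0$ \cite[Lemma 2.2.2]{BLGGT}, obtained by base change and so unramified above $p$. The multiplier is trivial on $G_E$, and $r_{\pi_0}$ factors through $\Gamma$ by lemma \ref{lem:factors}.
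\end{proof}

To pass to the usual normalization for unitary groups we need a twist. Let $\mathfrak{f}$ be a large power of $D\mathcal{O}_k$. In $(\mathcal{O}_k/\mathfrak{f})^\times$, the subgroups coming from the rational integers and from $\mathcal{O}_k^\times$ meet in $\{\pm1\}$, and $\delta(-1)=-1$. There is thus a character $\eta$ which is $\delta$ on the first subgroup and $u\mapsto u^{-1}$ on the second.

Extend $(\alpha)\mapsto\eta(\alpha)\alpha$ to an algebraic Hecke character $\psi$ of $k$. Then $\psi(\mathfrak{a}\overline{\mathfrak{a}})$ is the norm of $\mathfrak{a}$. The $p$-adic character attached to $\psi$, or its inverse, restricts to a character
\[
\theta:G_{E,S}\rightarrow\mathcal{O}_L^\times\qquad\mbox{with}\qquad\theta\theta^c=\varepsilon^{-1},
\]
for some finite extension $L$ of $\Q_p$. Twisting $\pi_0$ accordingly, we obtain a regular algebraic, conjugate self-dual, cuspidal $\Pi_0$ with
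\[
r_{\Pi_0}=r_{\pi_0}\otimes\theta^{n-1}.
\]
It is unramified above $p$ and outside $S$.

\subsection{~}

Let $\overline{\rho}$ be a semisimple $n$-dimensional representation of $G_{E,S}$ over the residue field of $L$, with $\overline{\rho}^\vee\simeq\overline{\rho}^c\otimes\varepsilon^{n-1}$. Consider the deformations of its determinant, in the sense of \cite{Ch2}, which satisfy the same duality. They are classified by a complete noetherian local $\mathcal{O}_L$-algebra $B$. Let $\mathcal{X}$ be the rigid generic fibre of $\mathrm{Spf}\,B$. Its \emph{automorphic points} are those given by regular algebraic, conjugate self-dual, cuspidal representations of $\GL_n(\mathbb{A}_E)$.

The following is the case $\chi=1$ of \cite[Theorem 1.2]{HS}. It does not require $\overline{\rho}$ to be irreducible.

\begin{thm}[Hernandez--Schraen]\label{thm:HS}
Suppose that the primes of $F$ above $p$ are unramified over $\Q$ and split in $E$, and that $\overline{\rho}$ is conveniently modular. Then the Zariski closure of the automorphic points in $\mathcal{X}$ contains an irreducible component of dimension $N$.
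\end{thm}

The condition of being conveniently modular asks for a classical point above $\overline{\rho}$ on the eigenvariety of a unitary similitude group. It holds when $\overline{\rho}$ comes from a cuspidal representation of the quasi-split unitary similitude group which is in the holomorphic discrete series at infinity, and is unramified at $p$ and outside $S$.

\begin{lem}\label{lem:convenient}
The representation $\overline{\rho}=(\overline{\theta}^{\,n-1})^{\oplus n}$ is conveniently modular.
\end{lem}

\begin{proof}
It is the semisimplified reduction of $r_{\Pi_0}$. Being regular algebraic, conjugate self-dual and cuspidal, $\Pi_0$ is a simple generic parameter for the quasi-split unitary group $U(n)$ attached to $E/F$. The global component group of such a parameter is trivial. By \cite[Theorem 2.5.2]{Mok}, every member of its packet thus occurs in the discrete spectrum.

Choose a member which is a holomorphic discrete series at the infinite places and is unramified above $p$ and outside $S$. It is tempered at infinity, hence cuspidal \cite{Wa}. By \cite{LS}, it occurs in the restriction of a cuspidal representation of the similitude group. After a twist by a Dirichlet character of the similitude factor, the latter is also unramified at $p$ and outside $S$. Its weight can be made as regular as we wish by increasing $m$ in lemma \ref{lem:form}.
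\end{proof}

\subsection{~}

For $\pi\in\mathcal{A}_n$, write $\lambda_\pi:R\rightarrow\Qb$ for the morphism that proposition \ref{prop:universal} attaches to $r_\pi$.

\begin{thm}\label{thm:Main}
Under \textbf{\upshape H($E$)}, the morphism $(\lambda_\pi)_{\pi\in\mathcal{A}_n}$ is an isomorphism of topological rings
\[
R=\Z_p[[V]]^{\On}\stackrel{\simeq}{\longrightarrow}\T_n.
\]
Every odd polarized representation of $\Gamma$ of dimension $n$ is attached to a continuous morphism $\T_n\rightarrow\Qb$.
\end{thm}

\begin{proof}
The morphism is continuous and sends $\sigma_t(\rho^u(\Frob_v))$ to $T_{v,t}$. Since $R$ is compact, its image is $\T_n$ by proposition \ref{prop:traces}. It remains to prove that it is injective.

Take $\overline{\rho}$ as in lemma \ref{lem:convenient} and put $R_L=R\otimes\mathcal{O}_L$. The determinant of $\rho^u\otimes\theta^{n-1}$ takes values in $R_L$ and deforms that of $\overline{\rho}$. It satisfies the required duality by \eqref{eq:polar}. It thus defines a morphism $B\rightarrow R_L$, which is surjective by proposition \ref{prop:traces}.

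Let $\Pi$ give an automorphic point of $\mathcal{X}$. By lemma \ref{lem:factors}, the representation $r_\Pi\otimes\theta^{1-n}$ factors through $\Gamma$. It is therefore $r_\pi$ for a twist $\pi\in\mathcal{A}_n$ of $\Pi$. By \eqref{eq:special}, the point defined by $\Pi$ is the composite
\[
B\longrightarrow R_L\stackrel{\lambda_\pi}{\longrightarrow}\Qb.
\]

Suppose now that a non-zero $a\in R$ is killed by every $\lambda_\pi$. All the automorphic points then lie in the closed analytic subspace of $\mathcal{X}$ defined by the quotient $R_L/aR_L$ of $B$. By proposition \ref{prop:invariants}, $R_L$ is a local domain of dimension $N+1$. Hence
\[
\dim R_L/aR_L\leq N\qquad\mbox{and}\qquad\dim\,(R_L/aR_L)[1/p]\leq N-1.
\]
So this subspace has dimension at most $N-1$, which contradicts theorem \ref{thm:HS}.

The last assertion now follows from proposition \ref{prop:universal}.
\end{proof}

\subsection{~}

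We turn to the two corollaries stated in the introduction.

\begin{cor}\label{cor:generators}
At least $2^{n-1}/n$ elements are needed to generate $\T_n$ as a topological $\Z_p$-algebra.
\end{cor}

\begin{proof}
The number of generators of $R$ is at least the dimension of $(A_+/A_+^2)\otimes\Q_p$. Setting $X_2=\dots=X_d=0$, we may assume that $d=1$. Then $V$ is the space of one matrix $X=X_0+X_1$.

Take the traces of the products of $X$ and ${}^tX$, up to cyclic permutation and transposition. By the second fundamental theorem for $\On$ \cite[\S8]{Pr}, they satisfy no polynomial relation of degree at most $n$ in $X$. Those of length $n$ are thus linearly independent modulo $A_+^2$. There are $2^n$ products of length $n$, and each class contains at most $2n$ of them.
\end{proof}

\begin{cor}\label{cor:summand}
Every continuous $\tau:\Gamma\rightarrow\GL_m(\Qb)$ is a direct summand of a representation attached to a continuous morphism $\T_{2m}\rightarrow\Qb$. Moreover
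\[
\bigcap_{n\geq2}\ \bigcap_{\pi\in\mathcal{A}_n}\ker r_\pi=1\qquad\mbox{in }\Gamma.
\]
\end{cor}

\begin{proof}
Let $W$ be the space of $\tau$. Let $\Gamma$ act on $W\oplus W^\vee$ by $\rho(g)=\tau(g)\oplus\tau^\vee(cgc)$. The symmetric form
\[
\langle(x,\xi),(y,\zeta)\rangle=\xi(y)+\zeta(x)
\]
shows that $\rho$ is odd polarized, and theorem \ref{thm:Main} gives the first assertion.

Let $g\neq1$ in $\Gamma$, and choose $\tau$ with finite image such that $\tau(g)\neq1$. Then $\tr\,\rho(g)\neq2m$. For $n=2m$, the element $\tr\,\rho^u(g)-2m$ of $R$ is therefore non-zero. By theorem \ref{thm:Main}, some $\lambda_\pi$ does not kill it, and then $r_\pi(g)\neq1$.
\end{proof}

\subsection{Some examples.}\label{sub:examples}

$(1)$ Let $E=k$, and let $p$ be an odd split prime which does not divide $h_k$. By class field theory $\Gamma^{ab}\simeq(1+p\Z_p)^2$, so $k$ is $p$-rational. Thus \textbf{H($k$)} holds as soon as no prime factor of $D$ is $\equiv1\bmod p$. This excludes only finitely many split primes. For $k=\Q(i)$, every $p\equiv1\bmod4$ is allowed.

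$(2)$ Let $p$ be any odd prime and $k=\Q(\sqrt{1-p})$. Then $p$ splits in $k$, and the prime factors of $D$ are smaller than $p$. If $D\leq4$, then $h_k=1$. Otherwise
\[
h_k=\frac{1}{2-\delta(2)}\sum_{0<a<D/2}\delta(a).
\]
Here $D\leq p-1$ if $D$ is odd, and $D\leq4(p-1)$ if $D$ is even. In both cases $h_k<p$, so \textbf{H($k$)} holds.

$(3)$ For $d=1$ and $n=2$, the invariants are freely generated by $\det X_0$, $\tr\,X_1$ and $\det X_1$. Hence $\T_2$ is a power series ring in three variables over $\Z_p$.

\medskip
To sum up, the freeness of $\Gamma$ places all its odd polarized representations in a single family over the ring of orthogonal invariants (proposition \ref{prop:universal}). The symmetric powers of one modular form give an automorphic point of this family in each rank (proposition \ref{prop:point}). The dimension bound of Hernandez and Schraen then forces the whole family to come from the Hecke algebra (theorem \ref{thm:Main}).

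\begin{thebibliography}{99}

\bibitem{Al} P.~B. Allen, \emph{On automorphic points in polarized deformation rings}, Amer. J. Math. 141 (2019).

\bibitem{Am} S.~A. Amitsur, \emph{On the characteristic polynomial of a sum of matrices}, Linear and Multilinear Algebra 8 (1980).

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{Be} J. Bella\"iche, \emph{Une repr\'esentation galoisienne universelle attach\'ee aux formes modulaires modulo $2$}, C. R. Math. Acad. Sci. Paris 350 (2012).

\bibitem{BC} J. Bella\"iche and G. Chenevier, \emph{The sign of Galois representations attached to automorphic forms for unitary groups}, Compos. Math. 147 (2011).

\bibitem{Bo} G. B\"ockle, \emph{On the density of modular points in universal deformation spaces}, Amer. J. Math. 123 (2001).

\bibitem{Bos} N. Boston, \emph{Explicit deformation of Galois representations}, Invent. Math. 103 (1991).

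\bibitem{Ch1} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Ch2} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, vol.~1, Cambridge Univ. Press, 2014.

\bibitem{GM} F.~Q. Gouv\^ea and B. Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, Amer. Math. Soc., 1998.

\bibitem{Gr} R. Greenberg, \emph{Galois representations with open image}, Ann. Math. Qu\'ebec 40 (2016).

\bibitem{HMS} E. Hellmann, C. Margerin and B. Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. 171 (2022).

\bibitem{HS} V. Hernandez and B. Schraen, \emph{The infinite fern in higher dimensions}, arXiv:2210.10564.

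\bibitem{Jo} N. Jochnowitz, \emph{A study of the local components of the Hecke algebra mod $l$}, Trans. Amer. Math. Soc. 270 (1982).

\bibitem{LS} J.-P. Labesse and J. Schwermer, \emph{Central morphisms and cuspidal automorphic representations}, J. Number Theory 205 (2019).

\bibitem{Mok} C.~P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem{MN} A. Movahhedi and T. Nguyen Quang Do, \emph{Sur l'arithm\'etique des corps de nombres $p$-rationnels}, S\'eminaire de Th\'eorie des Nombres, Paris 1987--88, Birkh\"auser, 1990.

\bibitem{NT} J. Newton and J.~A. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms, II}, Publ. Math. IH\'ES 134 (2021).

\bibitem{NS} J.-L. Nicolas and J.-P. Serre, \emph{Formes modulaires modulo $2$: structure de l'alg\`ebre de Hecke}, C. R. Math. Acad. Sci. Paris 350 (2012).

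\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem{Ri} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in Modular functions of one variable V, Lecture Notes in Math. 601, Springer, 1977.

\bibitem{Wa} N.~R. Wallach, \emph{On the constant term of a square integrable automorphic form}, in Operator algebras and group representations II, Pitman, 1984.

\bibitem{Zh} X. Zhang, \emph{Modular points and dimensions of Eisenstein deformation spaces}, arXiv:2512.21249.

\bibitem{Zu} A.~N. Zubkov, \emph{Invariants of an adjoint action of classical groups}, Algebra and Logic 38 (1999).

\end{thebibliography}

\end{document}
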